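\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}
\def\T{\mathbb{T}}\def\K{\mathbb{K}}\def\B{\mathbb{B}}\def\L{\mathbb{L}}
\def\Ac{\mathcal{A}}\def\Fc{\mathcal{F}}\def\Hc{\mathcal{H}}\def\Lc{\mathcal{L}}
\def\Pc{\mathcal{P}}\def\Sc{\mathcal{S}}\def\Vc{\mathcal{V}}\def\Wc{\mathcal{W}}
\def\Xc{\mathcal{X}}\def\g{\mathfrak{g}}\def\dirac{\boldsymbol{\delta}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}

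\begin{document}

\title{H\"ormander's theorem and ergodicity for flows of conditional laws:\\ two common Brownian motions are enough}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the flow of conditional laws of a McKean--Vlasov diffusion on the torus, with a nondegenerate individual noise and a finite dimensional common noise. If the vector fields of the common noise generate a dense Lie algebra, this flow is exponentially ergodic for \emph{every} smooth interaction, and weak propagation of chaos holds at rate $1/N$ uniformly in time. No convexity, monotonicity or smallness is required. In every dimension, two explicit vector fields of arbitrarily small amplitude satisfy the condition. As an application, we show that the ergodic HJB equation of a non-concave mean field control problem has a unique corrector, which describes the joint limit of long horizon and large population.
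\end{abstract}

\noindent{\bf AMS classification:} 60H15, 60H07, 37A25, 49N80, 35Q89.

\section{Introduction}

Let $\sigma_1,\ldots,\sigma_K$ be smooth vector fields on the $d$-dimensional torus $\T$, let $\nu>0$, and let $B$ and $W$ be independent Brownian motions of dimensions $d$ and $K$. Consider the equation
\begin{equation}\label{MKV}
\dd X_t=b(X_t,\mu_t)\dd t+\sqrt{2\nu}\dd B_t+\sum_{k=1}^K\sigma_k(X_t)\circ\dd W^k_t,
\qquad \mu_t:=\Law(X_t\,|\,W).
\end{equation}
The flow of conditional laws $\mu$ is a Markov process in the set $\Pc$ of probability measures on $\T$. Its generator is given by the chain rule for conditional laws. This rule can be found in Carmona \& Delarue \cite{CD} and dos Reis \& Platonov \cite{dRP}. Fadle, Talbi \& Touzi \cite{FTT} derive it by elementary means for continuous semimartingales, and Guo \& Zhang \cite{GZ} and Talbi \& Touzi \cite{TT} allow for jumps.

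Denote by $\delta_m$ the functional linear derivative, and set $\Xc_vf(m):=\int v\cdot\partial_y\delta_mf\dd m$ for a vector field $v$ on $\T$. The generator then has H\"ormander's form:
\begin{equation}\label{generator}
\Lc f(m)=\int\big(b(\cdot,m)\cdot\partial_y+\nu\Delta_y\big)\delta_mf\dd m+\frac12\sum_{k=1}^K\Xc_{\sigma_k}^2f(m),
\qquad\mbox{with}\quad [\Xc_v,\Xc_w]=\Xc_{[v,w]}.
\end{equation}

The last term of $\Lc$ acts in only $K$ directions of an infinite dimensional space. It is the main difficulty in the viscosity theory called for in \cite{FTT}, for which we refer to \cite{ZTZ,BCEQTZ,BEHZ}. We ask here what this term does to the dynamics. Without it, the flow $\mu$ may have many stationary states, see Dawson \cite{Dawson} and Carrillo, Gvalani, Pavliotis \& Schlichting \cite{CGPS}. The mean field approximation then typically breaks down over long times. Can a weak common noise of finite dimension remove these phase transitions, whatever the interaction?

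We show that it can. Our only structural condition is that $\sigma_1,\ldots,\sigma_K$ generate a dense Lie algebra. This condition involves neither $b$ nor the amplitude of the noise, and it can be met with $K=2$ in every dimension. On the circle, one may take $\sigma_1=\varepsilon$ and $\sigma_2=\varepsilon(\cos x+\cos2x)$ with any $\varepsilon\ne0$. Under this condition we prove that:

\noindent - for every smooth $b$, the process $\mu$ has a unique invariant law, which attracts all initial conditions exponentially fast;

\noindent - the weak error between the $N$-particle system and \eqref{MKV} is of order $1/N$, uniformly in time;

\noindent - for mean field control with an arbitrary Lipschitz reward, the ergodic HJB equation has a unique corrector.

The argument can be summarized as follows. Let $P_t$ be the semigroup of $\mu$.
\begin{itemize}
\item Suppose that a function $\phi$ annihilates all the variations of $\mu_1$ produced by shifts of $W$. Let $u$ solve the adjoint linearized equation with $u_1=\phi$, and set $Y^v_t:=\int v\cdot\nabla u_t\dd\mu_t$. Then $Y^{\sigma_k}\equiv0$. Although $u$ anticipates the noise, the It\=o--Wentzell formula leads to the pathwise expansion
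$$
Y^v_{t+\tau}-Y^v_t=\sum_kY^{[\sigma_k,v]}_t\,(W^k_{t+\tau}-W^k_t)+o(\sqrt\tau),
$$
in which $b$ does not appear. Hence $Y^v\equiv0$ on the whole Lie algebra, and $\phi$ is constant.
\item A variation of the initial law can therefore be approximated by random shifts of $W$. Thanks to the individual noise, the variations to be approximated form a compact set. An integration by parts gives $\sup|DP_1f|\le\eta\sup|Df|+C_\eta\osc f$ for every $\eta>0$, and similar bounds for higher derivatives.
\item With positive probability, the common noise gathers almost all the mass near one point before the drift has time to act. Together with the previous inequality, this yields a spectral gap.
\end{itemize}

To our knowledge, the earlier results on restoration of ergodicity need a special interaction, a strong noise, or an infinite dimensional noise. Delarue, Tanr\'e \& Maillet \cite{DTM} treat an additive common noise on $\R^d$, when the interaction attracts the particles towards their mean and the individual noise is small. Gess, Gvalani \& Martini \cite{GGM} use a divergence free transport noise which is mixing and sufficiently strong. Infinite dimensional noises are used in dimension one by Angeli, Barr\'e, Kolodziejczyk \& Ottobre \cite{ABKO} and Delarue \& Hammersley \cite{DH}, and for finite horizon uniqueness by Marx \cite{Marx} and Delarue \& Ouknine \cite{DO}. The uniform rate $1/N$ is obtained without common noise by Delarue \& Tse \cite{DT}, under stability conditions on the nonlinear flow. We follow their method to deduce it from the decay of the derivatives of $P_tf$.

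Several of our ideas come from stochastic fluid mechanics. The gradient inequality, and its use to obtain a spectral gap, are due to Hairer \& Mattingly \cite{HM1,HM2}. Kuksin, Nersesyan \& Shirikyan \cite{KNS} showed, for bounded noises, that almost sure density of the range of the linearization is enough for mixing on a compact state space. Bracket arguments for stochastic PDEs go back to Ocone \cite{Ocone}, and pathwise versions suited to anticipating processes appear in \cite{MP,FS,GH}. The ergodic theorems in these works do not cover \eqref{MKV}, where a white noise acts on $\mu$ through first order differential operators. Our proof is direct and uses neither Norris' lemma nor moment bounds on a Malliavin matrix. In return, our constants are not explicit.

Section \ref{sec:notations} fixes the notations. Section \ref{sec:Hormander} contains the H\"ormander theorem, and Section \ref{sec:ergodic} the ergodic theorem with examples. Section \ref{sec:control} deals with mean field control. The differentiability of the flow is proved in the Appendix.

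\section{Notations}\label{sec:notations}

We write $\T:=(\R/2\pi\mathbb Z)^d$. The set $\Pc$ is compact for the $1$-Wasserstein distance $\Wc_1$, and $\Lip$ refers to this distance. We denote by $\mathbb W$ the $1$-Wasserstein distance between probability measures on $(\Pc,\Wc_1)$, by $\dirac_x$ a Dirac mass, and by $\psi_\#m$ an image measure. We set $\osc f:=\sup f-\inf f$ and $[v,w]:=(v\cdot\nabla)w-(w\cdot\nabla)v$. The filtration of $W$ is $(\Fc^W_t)_{t\ge0}$.

The norm of the Sobolev space $H^s(\T)$ is $\|\cdot\|_s$. We fix an integer $r>d/2+3$ and write $\|\cdot\|:=\|\cdot\|_{-r}$. By Sobolev embedding and by mollification of Lipschitz functions,
\begin{equation}\label{distances}
C^{-1}\|m-m'\|\le\Wc_1(m,m')\le C\|m-m'\|^{1/r},\qquad m,m'\in\Pc.
\end{equation}
Let $\K:=\{\xi\in H^{-r}:\langle\xi,1\rangle=0\}$. We denote by $\B$ its closed unit ball, endowed with the topology of $H^{-r-1}$. It is a compact metric space.

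A map $f$ from $\Pc$ to a Banach space is called \emph{smooth} if, for each $j\ge0$, there are symmetric $j$-linear maps $D^jf(m)$ on $\K$, bounded uniformly in $m$, with $D^0f=f$ and
$$
\big\|D^jf(m')-D^jf(m)-D^{j+1}f(m)(\cdot,m'-m)\big\|\le C_j\|m'-m\|^2,\qquad m,m'\in\Pc.
$$
For scalar $f$ we set
$$
|f|_0:=\osc f,\qquad |f|_j:=\sup_{m\in\Pc}\|D^jf(m)\|,\quad j\ge1.
$$
The functional linear derivative is $\delta_mf(m,y)=Df(m)(\dirac_y-m)$, and similarly at second order. As $\Pc$ is convex, $\Lip f\le C|f|_1$ and $|f|_0\le C|f|_1$. Every function which is $1$-Lipschitz for $\|\cdot\|$ is a uniform limit of smooth maps with $|f|_1\le1$: extend it to $H^{-r}$, compose with a Fourier truncation, and mollify.

Throughout, the $\sigma_k$ are $C^\infty$. The drift $b:\T\times\Pc\to\R^d$ has functional linear derivatives $\delta_m^jb(x,m,y_1,\ldots,y_j)$ of all orders $j\ge0$. They are $C^\infty$ in $(x,y_1,\ldots,y_j)$, with all derivatives jointly continuous. This covers $b(x,m)=\int\beta(x,y)m(\dd y)$ for any smooth kernel $\beta$. Set
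$$
S_k\rho:=-\dv(\sigma_k\rho),\qquad \Ac:=\nu\Delta+\frac12\sum_kS_k^2,\qquad F(m):=-\dv\big(b(\cdot,m)m\big).
$$
The map $F:\Pc\to H^{-r-1}$ is smooth, and
$$
DF(m)\rho=-\dv\Big(b(\cdot,m)\rho+m\int\delta_mb(\cdot,m,y)\rho(\dd y)\Big)
$$
is bounded from $H^{-s}$ to $H^{-s-1}$, uniformly in $m$, for $s\in\{r,r+1\}$.

Equation \eqref{MKV} has Lipschitz coefficients and is well posed \cite{CD}. Its conditional law $\mu^m$, started from $m\in\Pc$, is an $\Fc^W$-adapted Feller process, with semigroup $P_tf(m):=\E f(\mu^m_t)$. It satisfies
\begin{equation}\label{FP}
\dd\mu_t=\big(\Ac\mu_t+F(\mu_t)\big)\dd t+\sum_kS_k\mu_t\dd W^k_t.
\end{equation}
For smooth $f$, the chain rule of \cite{CD,FTT} states that $f(\mu_t)-\int_0^t\Lc f(\mu_s)\dd s$ is a martingale. In the present notations, \eqref{generator} reads
$$
\Lc f(m)=Df(m)\big(\Ac m+F(m)\big)+\frac12\sum_kD^2f(m)(S_km,S_km).
$$

Let $\Hc$ be the countable set of $\R^K$-valued step functions on $[0,1]$ with rational values and rational jump times. Let $\Sc$ be the algebra of random variables $\gamma(W_{t_1},\ldots,W_{t_n})$ with $t_i\le1$ and $\gamma\in C_b^\infty$. The variations of $\mu^m$ solve linear equations of the form
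\begin{equation}\label{linear}
\dd\rho_t=\big(\Ac\rho_t+\Gamma_t\rho_t+g_t\big)\dd t+\sum_kS_k\rho_t\dd W^k_t.
\end{equation}
Take $\Gamma_t=DF(\mu^m_t)$. For $\xi\in\K$, we denote by $J^m\xi$ the solution with $\rho_0=\xi$ and $g=0$. For $h\in\Hc$, we denote by $\rho^{m,h}$ the solution with $\rho_0=0$ and $g_t=\sum_kh^k_tS_k\mu^m_t$. They are the derivatives of $\mu^m$ with respect to the initial law and to the noise. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:flow}
The processes $J^m\xi$ and $\rho^{m,h}$ are well defined, with continuous paths in $\K$. Let $p\ge2$, $j\ge1$, and let $f$ be a smooth scalar map.

{\rm(i)} $P_tf$ is smooth. For $t\le1$ and $\xi_1,\ldots,\xi_j\in\B$, we have $\E\|J^m_t\xi_1\|^p\le C_p$ and
$$
\Big|D^jP_tf(m)(\xi_1,\ldots,\xi_j)-\E\big[D^jf(\mu^m_t)(J^m_t\xi_1,\ldots,J^m_t\xi_j)\big]\Big|\le C_j\sum_{i=1}^{j-1}|f|_i .
$$

{\rm(ii)} The maps $(m,\xi)\mapsto J^m_1\xi$ on $\Pc\times\B$, and $m\mapsto\rho_1^{m,h}$ on $\Pc$, are continuous with values in $\L^p(\Fc^W_1;\K)$.

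{\rm(iii)} For $G\in\Sc$ and $h\in\Hc$, there is a constant $C_{G,h}$, independent of $m$ and $f$, such that
$$
\big|\E\big[G\,Df(\mu^m_1)\rho^{m,h}_1\big]\big|\le C_{G,h}|f|_0 .
$$
\end{lemma}

\section{H\"ormander's theorem}\label{sec:Hormander}

Let $\g$ be the Lie algebra generated by $\sigma_1,\ldots,\sigma_K$. It is the linear span of the countable set $\g_0$ formed by the $\sigma_k$ and the iterated brackets $[\sigma_{k_1},[\ldots,[\sigma_{k_{n-1}},\sigma_{k_n}]\ldots]]$.

\begin{assumption}\label{assum:H}
$\g$ is dense in $C(\T;\R^d)$ for the uniform norm.
\end{assumption}

\begin{theorem}\label{thm:Hormander}
Under Assumption \ref{assum:H}:

{\rm(i)} For every $m\in\Pc$, the span of $\{\rho^{m,h}_1:h\in\Hc\}$ is almost surely dense in $\K$.

{\rm(ii)} For every $j\ge1$ and $\eta>0$, there is a constant $C_{j,\eta}$ such that, for all smooth $f$,
$$
|P_1f|_j\le\eta\,|f|_j+C_{j,\eta}\sum_{i=0}^{j-1}|f|_i .
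$$
\end{theorem}

\begin{proof}
Steps 1 to 4 prove (i). In these steps $m$ is fixed and omitted from the notation.

\medskip\noindent{\it Step 1. Removing the stochastic integrals.}
Let $\Phi_t$ be the flow of $\dd\Phi_t=\sum_k\sigma_k(\Phi_t)\circ\dd W^k_t$. We use the following facts from Kunita \cite[Chapter 4]{Kunita}. The maps $\Phi_t$ are diffeomorphisms. Both $\Phi_t$ and $\Phi_t^{-1}$ are continuous in $t$ with values in $C^\infty$, and their $C^n$ norms have moments of all orders, uniformly in $t\le1$. For a smooth function $\varphi$ and a smooth vector field $v$, the processes $\varphi_t:=\varphi\circ\Phi_t^{-1}$ and $v_t:=(\nabla\Phi_t)^{-1}(v\circ\Phi_t)$ satisfy the It\=o--Wentzell identities
\begin{equation}\label{Kunita}
\dd\varphi_t=-\sum_k\sigma_k\cdot\nabla\varphi_t\circ\dd W^k_t,
\qquad
\dd v_t=\sum_k[\sigma_k,v]_t\circ\dd W^k_t .
\end{equation}

Let $\rho$ solve \eqref{linear}, and apply the product rule to $\langle\rho_t,\varphi_t\rangle$. Since the adjoint of $S_k$ is $\sigma_k\cdot\nabla$, the martingale parts cancel. So do the three terms containing $S_k^2$, whose coefficients are $\frac12$, $\frac12$ and $-1$. Hence
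\begin{equation}\label{pathwise}
\langle\rho_t,\varphi\circ\Phi_t^{-1}\rangle=\langle\rho_0,\varphi\rangle+\int_0^t\big\langle\nu\Delta\rho_s+\Gamma_s\rho_s+g_s,\varphi\circ\Phi_s^{-1}\big\rangle\dd s .
\end{equation}
By separability, outside one null set, this holds for all $t\le1$, all smooth $\varphi$, and all $\rho=\rho^h$ with $h\in\Hc$. It also holds for $\rho=\mu$, with $\Gamma=0$ and $g=F(\mu)$.

In particular, for fixed $\omega$, the measure $\tilde\mu_t:=(\Phi_t^{-1})_\#\mu_t$ solves a linear uniformly parabolic Fokker--Planck equation with coefficients in $C([0,1];C^\infty)$, and
\begin{equation}\label{Lipmu}
|\langle\tilde\mu_{t'}-\tilde\mu_t,\varphi\rangle|\le C(\omega)\,|t'-t|\,\|\varphi\|_{C^2}.
\end{equation}
By parabolic regularity and the strong maximum principle, $\tilde\mu_1$ has a smooth positive density. The same is then true of $\mu_1$.

\medskip\noindent{\it Step 2. A second null set.}
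Fix $v\in\g_0$ and a rational $t\in[0,1)$. Set $\tau_n:=2^{-n}(1-t)$ and $\zeta_n:=\tau_n^{-1/2}(W_{t+\tau_n}-W_t)$. By \eqref{Kunita}, the difference $v_{t+\tau_n}-v_t-\sqrt{\tau_n}\sum_k\zeta^k_n[\sigma_k,v]_t$ equals
$$
\sum_k\int_t^{t+\tau_n}\big([\sigma_k,v]_s-[\sigma_k,v]_t\big)\dd W^k_s+\frac12\sum_k\int_t^{t+\tau_n}[\sigma_k,[\sigma_k,v]]_s\dd s .
$$
Applying \eqref{Kunita} to $[\sigma_k,v]$, we see that this has norm $O(\tau_n)$ in $\L^2(\Omega;H^r)$. As $\sum_n\tau_n<\infty$, it follows that, almost surely,
\begin{equation}\label{expansion}
v_{t+\tau_n}-v_t=\sqrt{\tau_n}\sum_k\zeta^k_n\,[\sigma_k,v]_t+o(\sqrt{\tau_n}),\quad\mbox{uniformly on }\T .
\end{equation}
Each $\zeta_n$ is a standard Gaussian vector, so a given ball is visited infinitely often with positive probability. By Blumenthal's law this probability is one. Thus, almost surely,
\begin{equation}\label{rough}
\mbox{every point of $\R^K$ is a limit point of }(\zeta_n)_{n\ge1}.
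\end{equation}
We now fix $\omega$ such that the conclusions of Step 1 hold, and such that \eqref{expansion} and \eqref{rough} hold for all $v\in\g_0$ and all rational $t$. The next two steps are deterministic.

\medskip\noindent{\it Step 3. The adjoint equation.}
Let $\phi\in H^r$ satisfy $\langle\rho^h_1,\phi\rangle=0$ for all $h\in\Hc$. We have to show that $\phi$ is constant. The adjoint of $\Gamma_t=DF(\mu_t)$ is
$$
\Gamma_t^*u(y)=b(y,\mu_t)\cdot\nabla u(y)+\int\delta_mb(x,\mu_t,y)\cdot\nabla u(x)\,\mu_t(\dd x).
$$
Consider the backward equation
$$
\partial_t\tilde u_t+\big[(\nu\Delta+\Gamma_t^*)(\tilde u_t\circ\Phi_t^{-1})\big]\circ\Phi_t=0,\qquad\tilde u_1=\phi\circ\Phi_1 .
$$
It is linear and uniformly parabolic, with coefficients in $C([0,1];C^\infty)$, and its nonlocal term maps $H^r$ continuously into $C^\infty$. By the usual energy estimates, it has a solution $\tilde u\in C([0,1];H^r)\cap C^1([0,1);C^\infty)$. Set $u_t:=\tilde u_t\circ\Phi_t^{-1}$ and, for a smooth vector field $v$,
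$$
Y^v_t:=\langle\mu_t,v\cdot\nabla u_t\rangle=\langle\tilde\mu_t,v_t\cdot\nabla\tilde u_t\rangle .
$$
This is a continuous function of $t\in[0,1]$.

Identity \eqref{pathwise} contains no stochastic integral, so it extends to the time dependent test function $\tilde u$ on $[0,1)$. It gives $\frac{\dd}{\dd t}\langle\rho^h_t,u_t\rangle=\sum_kh^k_tY^{\sigma_k}_t$. Letting $t\to1$, we obtain
$$
0=\langle\rho^h_1,\phi\rangle=\sum_k\int_0^1h^k_t\,Y^{\sigma_k}_t\dd t,\qquad h\in\Hc .
$$
Therefore $Y^{\sigma_k}\equiv0$ for all $k$.

\medskip\noindent{\it Step 4. Brackets.}
Suppose that $Y^v\equiv0$ for some $v\in\g_0$, and let $t<1$ be rational. By \eqref{Lipmu} and the regularity of $\tilde u$,
$$
0=Y^v_{t+\tau_n}-Y^v_t=\big\langle\tilde\mu_t,(v_{t+\tau_n}-v_t)\cdot\nabla\tilde u_t\big\rangle+O(\tau_n).
$$
Dividing by $\sqrt{\tau_n}$ and using \eqref{expansion}, we get $\sum_k\zeta^k_nY_t^{[\sigma_k,v]}\to0$. By \eqref{rough}, this forces $Y_t^{[\sigma_k,v]}=0$ for each $k$. By continuity in $t$, $Y^{[\sigma_k,v]}\equiv0$.

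By induction and linearity, $Y^v\equiv0$ for all $v\in\g$. At $t=1$ this reads $\int v\cdot\nabla\phi\dd\mu_1=0$. Assumption \ref{assum:H} allows us to let $v$ tend to $\nabla\phi$ uniformly, so $\int|\nabla\phi|^2\dd\mu_1=0$. As $\mu_1$ has a positive density, $\phi$ is constant. This proves (i).

\medskip\noindent{\it Step 5. Proof of {\rm(ii)}.}
Let $p:=2j$. We first note that, for each $m$, the variables $G\rho^{m,h}_1$, with $G\in\Sc$ and $h\in\Hc$, span a dense subspace of $\L^p(\Fc^W_1;\K)$. Indeed, suppose that $\phi\in\L^{p/(p-1)}(\Fc^W_1;\K^*)$ annihilates them. Then $\langle\rho^{m,h}_1,\phi\rangle=0$ a.s. for each of the countably many $h$, and $\phi=0$ a.s. by (i).

By Lemma \ref{lem:flow} (i), it suffices to bound
$$
I(z):=\E\big[D^jf(\mu^m_1)(J^m_1\xi_1,\ldots,J^m_1\xi_j)\big],\qquad z=(m,\xi_1,\ldots,\xi_j)\in\Pc\times\B^j .
$$
Fix $\theta\in(0,1)$ and a point $z$. We can find finite sums
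$$
Z_1^m=\sum_iG_{1,i}\,\rho_1^{m,h_i},\qquad Z_l=\sum_iG_{l,i}\,e_{l,i},\quad 2\le l\le j,
$$
with $G_{l,i}\in\Sc$, $h_i\in\Hc$ and deterministic $e_{l,i}\in\K$, such that
$$
\|J^m_1\xi_1-Z^m_1\|_{\L^p}<\theta,\qquad\|J^m_1\xi_l-Z_l\|_{\L^p}<\theta,\quad2\le l\le j .
$$
By Lemma \ref{lem:flow} (ii), these inequalities remain true, with the same $G_{l,i}$, $h_i$ and $e_{l,i}$, on a neighbourhood $O$ of $z$. None of these choices depends on $f$. By H\"older's inequality, on $O$,
$$
\big|I-\E\big[D^jf(\mu^m_1)(Z^m_1,Z_2,\ldots,Z_j)\big]\big|\le C_j\,\theta\,|f|_j,
$$
where $C_j$ is independent of $\theta$ and $O$.

The last expectation is a finite sum of terms $\E[G\,D\hat f(\mu^m_1)\rho^{m,h}_1]$, with $G\in\Sc$ and $\hat f=D^{j-1}f(\cdot)(e_2,\ldots,e_j)$ for fixed $e_l\in\K$. When $j=1$, $\hat f=f$. By Lemma \ref{lem:flow} (iii), this sum is bounded by $C_O|f|_{j-1}$. We choose $\theta$ with $C_j\theta\le\eta$, and cover the compact set $\Pc\times\B^j$ by finitely many such neighbourhoods.
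\end{proof}

\section{The ergodic theorem}\label{sec:ergodic}

Along with \eqref{MKV}, we consider the particle system
$$
\dd X^i_t=b(X^i_t,\bar\mu^N_t)\dd t+\sqrt{2\nu}\dd B^i_t+\sum_k\sigma_k(X^i_t)\circ\dd W^k_t,
\qquad\bar\mu^N_t:=\frac1N\sum_{i=1}^N\dirac_{X^i_t},
$$
where $W,B^1,\ldots,B^N$ are independent of each other and of the initial positions. The following is our main result.

\begin{theorem}\label{thm:ergodic}
Under Assumption \ref{assum:H}, the process $\mu$ has a unique invariant law $\Pi$, and the support of $\Pi$ is $\Pc$. There are constants $c>0$, $C$ and $C_j$ such that the following holds for all $m\in\Pc$, $t\ge0$, $N\ge1$ and all smooth $f$.

{\rm(i)} We have
$$
\mathbb W\big(\Law(\mu^m_t),\Pi\big)\le Ce^{-ct},
\qquad\mbox{and}\qquad
|P_tf|_j\le C_je^{-ct}\sum_{i=1}^j|f|_i,\quad j\ge1.
$$

{\rm(ii)} If the $X^i_0$ are independent with law $m$, then
$$
\sup_{t\ge0}\big|\E f(\bar\mu^N_t)-\E f(\mu^m_t)\big|\le\frac CN\big(|f|_1+|f|_2\big).
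$$
For arbitrary initial positions, $|\E f(\bar\mu^N_t)-\Pi(f)|\le C(e^{-ct}+N^{-1})(|f|_1+|f|_2)$.

{\rm(iii)} If $\Pi'$ is the invariant law for another smooth drift $b'$, then
$$
|\Pi'(f)-\Pi(f)|\le C|f|_1\sup|b'-b|,
$$
with $C$ independent of $b'$.
\end{theorem}

We need a controllability property which is uniform over bounded drifts. Consider any filtered probability space on which $(B,W)$ is a Brownian motion. Let $X$ be an adapted process with
\begin{equation}\label{Rflow}
\dd X_t=\beta_t\dd t+\sqrt{2\nu}\dd B_t+\sum_k\sigma_k(X_t)\circ\dd W^k_t,
\end{equation}
where $\beta$ is progressively measurable and $|\beta|\le R$. We call $\mu_t:=\Law(X_t|W)$ an \emph{$R$-flow}. It is $\Fc^W$-adapted. By a \emph{flow map} we mean the time one map of a smooth time dependent vector field on $\T$.

\begin{lemma}\label{lem:support}
Suppose that Assumption \ref{assum:H} holds, and let $R,\eta>0$.

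{\rm(i)} Given flow maps $\psi_1,\ldots,\psi_n$, there are $\tau,p\in(0,1)$ such that, for every $R$-flow $\mu$, every $t\ge0$ and every $i$,
$$
\P\big[\Wc_1(\mu_{t+\tau},(\psi_i)_\#\mu_t)\le\eta\,\big|\,\Fc^W_t\big]\ge p,\quad\mbox{a.s.}
$$

{\rm(ii)} There is $p\in(0,1)$ such that, for all $R$-flows $\mu,\mu'$ and all Lipschitz $f:\Pc\to\R$,
$$
\E f(\mu_1)-\E f(\mu'_1)\le(1-p)\osc f+2p\eta\Lip f .
$$
\end{lemma}

\begin{proof}
{\it Step 1.} We use the classical argument of geometric control, see \cite{AS}. Let $\mathcal G$ be the uniform closure of the set of finite compositions of the maps $e^{s\sigma_k}$, $s\in\R$. It is stable under composition. Consider the smooth fields $v$ such that $e^{sv}\in\mathcal G$ for all $s\in\R$. By the Trotter and commutator formulas, they form a Lie algebra. By Gronwall's lemma, this algebra contains every smooth field which is a uniform limit of its elements. Hence it contains all smooth fields. Freezing the time variable on small intervals, we see that $\mathcal G$ contains all flow maps.

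For each $i$, there is therefore a piecewise linear path $w:[0,1]\to\R^K$ such that the time one map $\Psi$ of $\sum_k\dot w^k_s\sigma_k$ is uniformly within $\eta/2$ of $\psi_i$.

\medskip\noindent{\it Step 2.} Let $Z$ be the stochastic exponential of $\int_t^{t+\tau}\tau^{-1}\dot w_{(s-t)/\tau}\cdot\dd W_s$, and let $\Q:=Z\cdot\P$. Under $\Q$, on $[t,t+\tau]$, the process $X$ solves the differential equation defining $\Psi$, run at speed $1/\tau$. This equation is perturbed by a bounded drift and by a martingale with bounded coefficients. Gronwall's lemma gives
$$
\E^\Q\big[\dist(X_{t+\tau},\Psi(X_t))\,\big|\,\Fc^W_t\big]\le C_{w,R}\sqrt\tau .
$$
Since $Z$ is a function of $W$, conditional laws given $W$ are the same under $\P$ and $\Q$. So for small $\tau$, the event $E:=\{\Wc_1(\mu_{t+\tau},\Psi_\#\mu_t)\le\eta/2\}$ satisfies $\Q[E|\Fc^W_t]\ge\frac12$. By the Cauchy--Schwarz inequality,
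$$
\P[E|\Fc^W_t]\ge\frac1{4\,\E[Z^2|\Fc^W_t]}=\frac14\exp\Big(-\frac1\tau\int_0^1|\dot w_s|^2\dd s\Big).
$$
The same $\tau$ can be used for all $i$, which proves (i).

\medskip\noindent{\it Step 3.} Given $m\in\Pc$, choose $z$ with $|z|<\eta/2$ such that $m$ charges none of the sets $\{x_l=z_l+\pi\}$. The flow of the field $(-\sin(x_l-z_l))_{l\le d}$ drives $m$-almost every point to $z$. Hence some flow map $\psi$ satisfies $\Wc_1(\psi_\#m,\dirac_0)<\eta/2$. This condition is open in $m$, so finitely many maps $\psi_1,\ldots,\psi_n$ serve for all $m\in\Pc$.

Apply (i) to these maps, with $\eta/2$ and $t=1-\tau$. We get $\P[\Wc_1(\mu_1,\dirac_0)\le\eta]\ge p$ for every $R$-flow. Consequently,
$$
(1-p)\inf f+p\big(f(\dirac_0)-\eta\Lip f\big)\le\E f(\mu_1)\le(1-p)\sup f+p\big(f(\dirac_0)+\eta\Lip f\big),
$$
and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ergodic}]
{\it Step 1. Spectral gap.}
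The flows $\mu^m$ are $R$-flows with $R=\sup|b|$. By Theorem \ref{thm:Hormander} (ii), there is $M>0$ such that
$$
|P_1f|_1\le\tfrac12|f|_1+M|f|_0 .
$$
Since $\Lip f\le C|f|_1$, Lemma \ref{lem:support} (ii) with $\eta$ small enough provides $p\in(0,1)$ such that
$$
|P_1f|_0\le(1-p)|f|_0+\frac p{8M}|f|_1 .
$$
Set $[f]:=\max\{|f|_0,|f|_1/(4M)\}$. The two inequalities give $[P_1f]\le e^{-c}[f]$, where $e^{-c}:=\max\{\frac34,1-\frac p2\}$. This proves the bound on $|P_nf|_1$ at integer times.

Suppose that the bound on $|P_nf|_i$ holds for $1\le i<j$. Theorem \ref{thm:Hormander} (ii) with $\eta=e^{-c}/2$ gives
$$
|P_{n+1}f|_j\le\tfrac12e^{-c}|P_nf|_j+Ce^{-cn}\sum_{i=1}^{j-1}|f|_i,
$$
which implies the bound at order $j$. Lemma \ref{lem:flow} (i) extends it to all $t\ge0$.

An invariant law $\Pi$ exists because $\mu$ is a Feller process on a compact space. Any such law satisfies
\begin{equation}\label{mixing}
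|P_tf(m)-\Pi(f)|\le|P_tf|_0\le Ce^{-ct}|f|_1 .
\end{equation}
By approximation, this extends to the functions which are Lipschitz for $\|\cdot\|$. So $\Pi$ is unique, and Kantorovich duality gives a coupling of $\Law(\mu^m_t)$ and $\Pi$ whose mean $\|\cdot\|$-distance is at most $Ce^{-ct}$. By \eqref{distances} and Jensen's inequality, (i) holds after replacing $c$ by $c/r$.

\medskip\noindent{\it Step 2. Support.}
By Step 1 in the proof of Theorem \ref{thm:Hormander}, $\Pi$ is carried by smooth positive densities. Let $m_0$ be such a density in the support of $\Pi$, and let $m_1$ be any other smooth positive density. Following Moser, let $\psi$ be the flow map of
$$
\frac{\nabla\Delta^{-1}(m_0-m_1)}{(1-s)m_0+sm_1},\qquad s\in[0,1],
$$
so that $\psi_\#m_0=m_1$. The open set $O:=\{m:\Wc_1(\psi_\#m,m_1)<\eta\}$ has $\Pi(O)>0$. By invariance and Lemma \ref{lem:support} (i), the ball of radius $2\eta$ around $m_1$ has $\Pi$-measure at least $p\,\Pi(O)>0$. Such densities $m_1$ are dense in $\Pc$.

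\medskip\noindent{\it Step 3. Particles.}
The empirical measure satisfies \eqref{FP} with the additional martingale term $-\frac{\sqrt{2\nu}}N\sum_i\nabla\dirac_{X^i_t}\cdot\dd B^i_t$. By the finite dimensional It\=o formula, the drift of $f(\bar\mu^N_t)$ is
$$
\Lc f(\bar\mu^N_t)+\frac\nu{N^2}\sum_{i=1}^N\sum_{l=1}^dD^2f(\bar\mu^N_t)\big(\partial_l\dirac_{X^i_t},\partial_l\dirac_{X^i_t}\big),
$$
and the last term is at most $C|f|_2/N$ in absolute value.

Let $\tau:=t/n$, $t_i:=i\tau$ and $f_i:=P_{t-t_i}f$. The chain rule gives $f_{i-1}=f_i+\int_0^\tau P_s\Lc f_i\dd s$. Therefore
$$
\big|\E\big[f_i(\bar\mu^N_{t_i})-f_{i-1}(\bar\mu^N_{t_{i-1}})\big]\big|
\le\frac{C\tau}N|f_i|_2+\int_0^\tau\big|\E\big[\Lc f_i(\bar\mu^N_{t_{i-1}+s})-P_s\Lc f_i(\bar\mu^N_{t_{i-1}})\big]\big|\dd s .
$$
Since $H^r\subset C^3$, the maps $m\mapsto\Ac m+F(m)$ and $m\mapsto S_km$ are Lipschitz from $(\Pc,\Wc_1)$ to $\K$. By (i), the functions $\Lc f_i$ are then Lipschitz, uniformly in $i$ and $n$. Both flows move by $O(\sqrt\tau)$ in mean $\Wc_1$-distance during a time $\tau$, so the last integral is $O(\tau^{3/2})$. Summing over $i$, using (i) and letting $n\to\infty$, we obtain
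$$
\big|\E f(\bar\mu^N_t)-\E P_tf(\bar\mu^N_0)\big|\le\frac CN\big(|f|_1+|f|_2\big)\int_0^te^{-cs}\dd s .
$$
Together with \eqref{mixing}, this gives the second claim of (ii). If the initial positions are independent with law $m$, then $\E\bar\mu^N_0=m$ and $\E\|\bar\mu^N_0-m\|^2\le C/N$. Taylor's formula gives $|\E P_tf(\bar\mu^N_0)-P_tf(m)|\le C|P_tf|_2/N$, and the first claim follows.

\medskip\noindent{\it Step 4. Stability.}
The generator $\Lc'$ associated with $b'$ satisfies $|\Lc'f-\Lc f|\le C|f|_1\sup|b'-b|$. We repeat Step 3 with the stationary flow of law $\Pi'$ in place of $\bar\mu^N$. This yields $|\Pi'(f)-\Pi'(P_tf)|\le C|f|_1\sup|b'-b|$, and we let $t\to\infty$.
\end{proof}

\subsection{Examples}

\subsubsection{Two Brownian motions in any dimension}

Assumption \ref{assum:H} is unchanged when the $\sigma_k$ are multiplied by nonzero constants. The noises below may thus be taken arbitrarily small.

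\begin{proposition}\label{prop:two}
Let $\sigma_1$ be a constant vector whose coordinates are linearly independent over the rationals. Then Assumption \ref{assum:H} holds with $K=2$ and
$$
\sigma_2=\sum_{j=1}^d\Big[(\cos x_j+\cos2x_j)\,\partial_j+\sum_{l\ne j}\cos\big((l+2)x_j\big)\,\partial_l\Big].
$$
For each $D\ge d+2$, it also holds for every trigonometric polynomial field $\sigma_2$ with frequencies $|n|\le D$, outside a proper algebraic subset.
\end{proposition}

\begin{proof}
The operator $[\sigma_1,\cdot]$ multiplies the Fourier component of frequency $n$ by $i\,n\cdot\sigma_1$, and these numbers are distinct. So the complexification of $\g$ contains each Fourier component of $\sigma_2$. For integers $a,a'$, for $n\in\mathbb Z^d$ and $l\ne j$, we have
\begin{align*}
[e^{iax_j}\partial_j,e^{ia'x_j}\partial_j]&=i(a'-a)e^{i(a+a')x_j}\partial_j,
&[e^{iax_j}\partial_j,e^{ia'x_j}\partial_l]&=ia'e^{i(a+a')x_j}\partial_l,\\
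[e^{iax_j}\partial_l,e^{in\cdot x}\partial_l]&=in_l\,e^{iax_j}e^{in\cdot x}\partial_l,
&[e^{-ix_l}\partial_l,e^{ix_l}e^{in\cdot x}\partial_l]&=i(n_l+2)e^{in\cdot x}\partial_l .
\end{align*}
Starting from the components of the explicit field, the first identity produces all the $e^{iax_j}\partial_j$, and the second all the $e^{iax_j}\partial_l$. The third then gives $e^{in\cdot x}\partial_l$ whenever $n_l\neq0$, and the fourth covers $n_l=0$. Thus $\g$ contains all trigonometric polynomial fields.

In particular, for each $|n|\le D$, there are $d$ iterated brackets of Fourier components of $\sigma_2$, of total frequency $n$, which are linearly independent. Their determinant is a nonzero polynomial in the coefficients of $\sigma_2$. Wherever none of these determinants vanishes, $\g$ contains all fields with frequencies $|n|\le D$. By the first part, it then contains all trigonometric polynomial fields.
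\end{proof}

\subsubsection{The Kuramoto model}

Let $d=1$ and $b(x,m)=\kappa\int\sin(y-x)m(\dd y)$ with $\kappa>2\nu$. Without common noise, the uniform law and a circle of synchronized laws are stationary \cite{CGPS}. An additive common noise $\sigma_1=\varepsilon$ only rotates the deterministic flow by $\varepsilon W_t$. Two invariant laws on $\Pc$ remain, however large $\varepsilon$ is, so Assumption \ref{assum:H} cannot be replaced by ellipticity of the common noise on $\T$. Once the field $\sigma_2=\varepsilon(\cos x+\cos2x)$ is added, Theorem \ref{thm:ergodic} applies for all $\kappa$ and all $\varepsilon\ne0$. The invariant law is then unique and depends continuously on $\kappa$.

\section{Application to Mean-Field Control: the Ergodic HJB Equation}\label{sec:control}

Let $A$ be a compact subset of a Euclidean space. Let $\beta:\T\times A\to\R^d$ and $\ell:\T\times\Pc\times A\to\R$ be continuous, and Lipschitz in $(x,m)$ uniformly in $a$. The interaction is thus in the reward, and no concavity in $m$ is assumed.

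A control starting from $m$ consists of a filtered probability space carrying the Brownian motion $(B,W)$, an initial variable $X_0$ of law $m$, and a progressively measurable $A$-valued process $\alpha$. The state follows \eqref{Rflow} with $\beta_t=\beta(X_t,\alpha_t)$, and $\mu_t=\Law(X_t|W)$. For $g\in C(\Pc)$, the value function is
$$
\Vc_Tg(m):=\sup\,\E\Big[\int_0^T\ell(X_t,\mu_t,\alpha_t)\dd t+g(\mu_T)\Big].
$$
We denote by $\Vc^N_Tg(\mathbf x)$ the value of the corresponding centralized problem for $N$ particles started from $\mathbf x\in\T^N$. There, $\mu$ is replaced by the empirical measure and the running reward is averaged over the particles. We write $m_{\mathbf x}:=\frac1N\sum_i\dirac_{x_i}$.

We use two results of Djete, Possama\"i \& Tan \cite{DPT1,DPT2}. First, the strong and weak formulations have the same value and satisfy the dynamic programming principle. Our class of controls lies between the two, so $\Vc_{t+s}=\Vc_t\Vc_s$. Second, as the common noise is not controlled, for fixed $T$ and $g$ and any sequence $(x_i)_{i\ge1}$ whose empirical measures converge to $m$,
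\begin{equation}\label{finitehorizon}
\Vc^N_Tg(x_1,\ldots,x_N)\longrightarrow\Vc_Tg(m).
\end{equation}

A \emph{corrector} is a function $\chi\in C(\Pc)$ such that, for some $\lambda\in\R$,
\begin{equation}\label{corrector}
\Vc_t\chi=\chi+\lambda t,\qquad t\ge0 .
\end{equation}
This is the integrated form of the ergodic version of the HJB equation derived in \cite{FTT}:
$$
\lambda=\int\Big(\sup_{a\in A}\big\{\ell(y,m,a)+\beta(y,a)\cdot\partial_y\delta_m\chi\big\}+\nu\Delta_y\delta_m\chi\Big)m(\dd y)+\frac12\sum_k\Xc_{\sigma_k}^2\chi .
$$
We work with \eqref{corrector}, which requires no smoothness of $\chi$.

Without common noise, correctors are the subject of weak KAM theory, where uniqueness is not expected in general. See Cardaliaguet \& Masoero \cite{CM}, and Bayraktar \& Zitridis \cite{BZ} for the long time behaviour of first order equations. With common noise, the long time behaviour is known under monotonicity \cite{CMY} and for linear-quadratic problems \cite{BJ}.

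\begin{theorem}\label{thm:control}
Under Assumption \ref{assum:H}, there is a corrector $\chi$. It is Lipschitz and unique up to an additive constant, and $\lambda$ is unique. Moreover, for every $g\in C(\Pc)$:

{\rm(i)} $\Vc_Tg-\lambda T-\chi$ converges uniformly to a constant as $T\to\infty$;

{\rm(ii)} $\osc_{\mathbf x}\big(\Vc^N_Tg(\mathbf x)-\chi(m_{\mathbf x})\big)\to0$ as $\min(N,T)\to\infty$.
\end{theorem}

Optimal feedbacks need not be smooth, so Theorem \ref{thm:ergodic} does not apply to them, and we obtain no rate here. Lemma \ref{lem:support} plays the role of the strong maximum principle in Barles \& Souganidis \cite{BS}.

\begin{proof}
The operators $\Vc_t$ and $\Vc^N_t$ are monotone and commute with the addition of constants. They are therefore nonexpansive for the uniform norm and for the oscillation, and it suffices to prove (i) and (ii) for Lipschitz $g$.

\medskip\noindent{\it Step 1.} We show that
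\begin{equation}\label{unifLip}
\Lip\Vc_Tg\le C(1+\Lip g),\qquad T\ge0,
\end{equation}
by reflection coupling, as in \cite{Eberle}. Take a control $(X,\alpha)$ starting from $m$. After enlarging the initial $\sigma$-field, choose $X'_0$ of law $m'$ with $\E\dist(X_0,X'_0)=\Wc_1(m,m')$. Lift both processes to $\R^d$, starting from nearest representatives, and set $Z:=X-X'$ and $e:=Z/|Z|$.

Let $X'$ be driven by the same $\alpha$ and $W$, and by $\dd B':=(I-2ee^\intercal)\dd B$, until $Z$ vanishes. From then on, set $B'$ to have the increments of $B$, so that $X'=X$. Each time $|Z|$ reaches $2\pi\sqrt d$, replace $X'$ by its representative nearest to $X$. This at least halves $|Z|$, so these times do not accumulate. By L\'evy's theorem, $(X',\alpha)$ is a control starting from $m'$.

Before it vanishes, and between its downward jumps, $|Z|$ has a bounded drift and a quadratic variation of density at least $8\nu$. Let $\varphi(s):=1-e^{-\kappa s}$. For $\kappa$ large enough, the drift of $\varphi(|Z|)$ is at most $-c\,\varphi(|Z|)$ for some $c>0$. As $\varphi(s)$ is comparable to $s$ on $[0,2\pi\sqrt d]$,
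$$
\E\Wc_1(\mu_t,\mu'_t)\le\E\dist(X_t,X'_t)\le Ce^{-ct}\Wc_1(m,m').
$$
Comparing the two rewards gives \eqref{unifLip}. The function $\Vc^N_Tg$ is symmetric, and the same coupling applied to each particle shows that it satisfies \eqref{unifLip} as a function of $m_{\mathbf x}$, uniformly in $N$.

\medskip\noindent{\it Step 2.} We claim that, for each $L$,
$$
\omega_L(T):=\sup\big\{\osc(\Vc_Tg-\Vc_Tg'):\Lip g,\Lip g'\le L\big\}\longrightarrow0,\quad\mbox{as }T\to\infty .
$$
Let $f_n:=\Vc_ng-\Vc_ng'$. By \eqref{unifLip}, $\Lip f_n\le L':=2C(1+L)$. By dynamic programming, $f_{n+1}(m)$ lies between the infimum and the supremum of $\E f_n(\mu_1)$ over the controls starting from $m$. These are all $R$-flows with $R=\sup|\beta|$. For each $\eta>0$, Lemma \ref{lem:support} (ii) gives
$$
\osc f_{n+1}\le(1-p)\osc f_n+2p\eta L' .
$$
Hence $\limsup_n\omega_L(n)\le2\eta L'$. The claim follows, as $\eta$ is arbitrary and $\omega_L$ is nonincreasing.

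\medskip\noindent{\it Step 3.} Fix a Lipschitz $g$, and let $L$ be the right hand side of \eqref{unifLip}. Step 2 with $g'=\Vc_sg$ shows that $(\Vc_Tg)_{T\ge0}$ is Cauchy in $C(\Pc)/\R$. Its limit $\chi$ is $L$-Lipschitz, and $\Vc_t\chi-\chi$ is a constant for each $t$. This constant is additive and locally bounded in $t$, so it equals $\lambda t$ for some $\lambda$.

By monotonicity, the maximum of $\Vc_Tg-\lambda T-\chi$ is nonincreasing in $T$ and its minimum is nondecreasing. Their difference tends to zero, which proves (i). Applying (i) with $g$ equal to another corrector proves uniqueness.

\medskip\noindent{\it Step 4.} For fixed $s$, it follows from \eqref{finitehorizon}, Step 1 and the Arzel\`a--Ascoli theorem that
$$
\epsilon_N(s):=\sup\big\{|\Vc^N_sg'(\mathbf x)-\Vc_sg'(m_{\mathbf x})|:\mathbf x\in\T^N,\ \Lip g'\le L\big\}\longrightarrow0 .
$$
For $T\ge s$, extend $\Vc^N_{T-s}g$ to an $L$-Lipschitz function $g'$ on $\Pc$. The finite dimensional dynamic programming principle gives $\Vc^N_Tg=\Vc^N_sg'$. Therefore
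$$
\osc_{\mathbf x}\big(\Vc^N_Tg(\mathbf x)-\chi(m_{\mathbf x})\big)\le2\epsilon_N(s)+\osc(\Vc_sg'-\Vc_s\chi)\le2\epsilon_N(s)+\omega_L(s).
$$
We obtain (ii) by letting $N\to\infty$, and then $s\to\infty$.
\end{proof}

\section{Appendix: Proof of Lemma \ref{lem:flow}}

We work on $[0,1]$. The smoothness of $P_tf$ for larger $t$ follows from the semigroup property.

\medskip\noindent{\it Step 1. The linear equation.}
Let $s\in\{r,r+1\}$, and let $\Gamma$ be a progressively measurable process which is uniformly bounded from $H^{-s}$ to $H^{-s-1}$. With $\Lambda:=(1-\Delta)^{1/2}$, the pseudodifferential operator $Q:=\Lambda^{-s}S_k\Lambda^s$ has order one and a purely imaginary principal symbol. So $E:=Q+Q^*$ and $[E,Q]$ have order zero. In $L^2$, we have
$$
(Q\varphi,\varphi)=\tfrac12(E\varphi,\varphi),\qquad(Q^2\varphi,\varphi)+(Q\varphi,Q\varphi)=\tfrac12\big(([E,Q]+E^2)\varphi,\varphi\big).
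$$
Hence $|(\rho,S_k\rho)_{-s}|\le C\|\rho\|^2_{-s}$, and by Young's inequality,
$$
2(\rho,\Ac\rho+\Gamma_t\rho+g)_{-s}+\sum_k\|S_k\rho\|^2_{-s}\le-\nu\|\rho\|^2_{1-s}+C\|\rho\|^2_{-s}+C\|g\|^2_{-s-1}.
$$
This is the coercivity condition of Krylov \& Rozovskii \cite{KR}. Thus \eqref{linear} has a unique square integrable solution with paths in $C([0,1];H^{-s})\cap L^2(0,1;H^{1-s})$, and It\=o's formula holds for $\|\rho_t\|_{-s}^2$. The BDG and Gronwall inequalities give, for $p\ge2$,
\begin{equation}\label{energy}
\E\Big[\sup_{t\le1}\|\rho_t\|^p_{-s}+\Big(\int_0^1\|\rho_t\|^2_{1-s}\dd t\Big)^{p/2}\Big]
\le C_p\,\E\Big[\|\rho_0\|^p_{-s}+\Big(\int_0^1\|g_t\|^2_{-s-1}\dd t\Big)^{p/2}\Big].
\end{equation}
The same holds from any initial time. All the variations below have zero mass, since their equations are in divergence form.

\medskip\noindent{\it Step 2. Proof of {\rm(i)}.}
Fix $m,m'\in\Pc$ and $\xi_1,\ldots,\xi_j\in\B$. Set $\xi_0:=m'-m$, $\epsilon:=\|\xi_0\|$ and $\mu:=\mu^m$. We write $O(\epsilon^n)$ for a process whose supremum in time has $\L^p$ norm at most $C_p\epsilon^n$ for every $p$. States are measured in $H^{-r}$, and drifts in $H^{-r-1}$.

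Let $\mu^\emptyset:=\mu$ and $F^\emptyset:=F(\mu)$. For nonempty $I\subset\{0,\ldots,j\}$, define $\mu^I$ recursively by
$$
\dd\mu^I=(\Ac\mu^I+F^I)\dd t+\sum_kS_k\mu^I\dd W^k,
\qquad
F^I:=\sum_{\{I_1,\ldots,I_n\}}D^nF(\mu)(\mu^{I_1},\ldots,\mu^{I_n}),
$$
where the sum runs over the partitions of $I$. The initial value is $\xi_i$ if $I=\{i\}$, and $0$ if $|I|\ge2$. This is an equation of type \eqref{linear} with $\Gamma=DF(\mu)$, and $\mu^{\{i\}}=J^m\xi_i$. The process $\mu^I$ is symmetric and multilinear in $(\xi_i)_{i\in I}$. By \eqref{energy} and H\"older's inequality, it is $O(1)$, and it is $O(\epsilon)$ if $0\in I$.

Denote by primes the same objects built from $m'$. We claim that
$$
e^I:=\mu'^I-\mu^I-\mu^{I\cup\{0\}}=O(\epsilon^2),\qquad I\subset\{1,\ldots,j\}.
$$
Note that $e^I_0=0$. The difference $\mu'-\mu$ solves \eqref{linear} with $\Gamma=\int_0^1DF(\mu+\theta(\mu'-\mu))\dd\theta$ and $g=0$, so it is $O(\epsilon)$. Then $e^\emptyset$ solves \eqref{linear} with $\Gamma=DF(\mu)$ and $g=O(\epsilon^2)$. This proves the claim for $I=\emptyset$.

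Suppose that the claim holds for all proper subsets of $I$. In $F'^I$, substitute
$$
\mu'^{I_l}=\mu^{I_l}+\mu^{I_l\cup\{0\}}+e^{I_l},
\qquad
D^nF(\mu')=D^nF(\mu)+D^{n+1}F(\mu)(\cdot,\mu^{\{0\}})+O(\epsilon^2).
$$
Each partition of $I\cup\{0\}$ arises in exactly one way from a partition of $I$, either by adding $0$ to a block or by adding the block $\{0\}$. Therefore
$$
F'^I-F^I-F^{I\cup\{0\}}=DF(\mu')e^I+O(\epsilon^2),
$$
and \eqref{energy} proves the claim for $I$.

The same substitution with $f$ in place of $F$ shows that $P_tf$ is smooth, with
$$
D^jP_tf(m)(\xi_1,\ldots,\xi_j)=\sum_{\{I_1,\ldots,I_n\}}\E\big[D^nf(\mu_t)(\mu_t^{I_1},\ldots,\mu_t^{I_n})\big],
$$
the sum running over the partitions of $\{1,\ldots,j\}$. Isolating the partition into singletons gives (i).

\medskip\noindent{\it Step 3. Proof of {\rm(ii)}.}
Apply \eqref{energy} with $s=r$ on $[t,1]$, integrate in $t$, and then apply it with $s=r+1$. This gives
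$$
\E\|J^m_1\xi\|^2\le C\,\E\int_0^1\|J^m_t\xi\|^2\dd t\le C\|\xi\|^2_{-r-1}.
$$
By Step 2, we also have $\|J^{m'}_1\xi-J^m_1\xi\|_{\L^2}\le C\|m'-m\|$ for $\xi\in\B$. So $(m,\xi)\mapsto J_1^m\xi$ is continuous from $\Pc\times\B$ to $\L^2$. It is bounded in every $\L^p$, hence continuous in every $\L^p$. Finally, $\rho^{m',h}-\rho^{m,h}$ solves \eqref{linear} with $\Gamma=DF(\mu')$ and
$$
g=\big(DF(\mu')-DF(\mu)\big)\rho^{m,h}+\sum_kh^kS_k(\mu'-\mu)=O(\epsilon).
$$

\medskip\noindent{\it Step 4. Proof of {\rm(iii)}.}
View $\mu=\mu^m$ as a functional of $W$, and let $\mu^\theta$ be its value at $W+\theta\int_0^\cdot h_s\dd s$. By the Cameron--Martin theorem, $\mu^\theta$ solves \eqref{FP} with the additional drift $\theta\sum_kh^kS_k\mu^\theta$. As in Step 2, \eqref{energy} gives first $\mu^\theta-\mu=O(\theta)$, and then $\mu^\theta-\mu-\theta\rho^{m,h}=O(\theta^2)$. Differentiating the Cameron--Martin formula for $Gf(\mu_1)$ at $\theta=0$, we obtain
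$$
\E\big[G\,Df(\mu_1)\rho^{m,h}_1\big]=\E\Big[f(\mu_1)\Big(G\int_0^1h_s\cdot\dd W_s-\partial_hG\Big)\Big],
$$
where $\partial_hG$ is the derivative of $G$ along the shift, a bounded random variable. The left hand side is unchanged when a constant is subtracted from $f$, and (iii) follows. \qed

\end{document}
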